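\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title[Blow-up for the biharmonic map heat flow]{Finite time blow-up for the biharmonic map heat flow into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
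\keywords{Biharmonic maps, heat flow, bubbling, finite time blow-up, non-uniqueness}

\begin{document}

\begin{abstract}
We prove that on every closed Riemannian four-manifold, every homotopy class of maps into $\Ss^4$ contains smooth initial data for which the extrinsic biharmonic map heat flow becomes singular in finite time. No symmetry is assumed. We also show that for an open and dense set of smooth initial data the flow has a second solution, in which a bubble is born at time zero. Both results rest on a quantitative obstruction to bubbling for approximate biharmonic maps.
\end{abstract}

\maketitle

\section{Introduction}

The harmonic map heat flow from a closed surface is the model of a geometric flow in its critical dimension. Struwe \cite{St} showed that it can only become singular by splitting off harmonic spheres, or ``bubbles''. The energy identity and the no-neck property for approximate harmonic maps \cite{DT,QT} describe how this happens, but they do not say whether it ever happens in finite time. For the target $\Ss^2$ that question was settled by Chang, Ding and Ye \cite{CDY}, who used rotational symmetry and the maximum principle. Later Rapha\"el and Schweyer \cite{RS} found blow-up rates, and D\'avila, del Pino and Wei \cite{DPW} removed the symmetry on planar domains by a gluing construction.

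Here we study the same question for the fourth order flow. Let $M$ be a closed, connected Riemannian four-manifold. For $u:M\to\Ss^n\subset\Real^{n+1}$ put
\[
E(u):=\int_M|\Delta u|^2,\qquad \tau(u):=\Delta^2u-(u\cdot\Delta^2u)\,u .
\]

\begin{defn}
The map $u$ is an \emph{$f$-approximate biharmonic map} if $\tau(u)=f$. The \emph{(extrinsic) biharmonic map heat flow} is the equation
\begin{equation}\label{flow}
\partial_tu=-\tau(u).
\end{equation}
\end{defn}

Lamm \cite{La} proved that solutions with small energy are global. Gastel \cite{Ga} and Wang \cite{Wa2} constructed global weak solutions with at most finitely many singular times; see also Moser \cite{Mo}. Each time slice of a solution is an approximate biharmonic map, and the bubbling of such maps is described by the energy identities of \cite{HM,LR,WZ} and by the no-neck theorems of Breiner and Lamm \cite{BL} and Liu and Yin \cite{LY1}.

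Much less is known about whether singular times occur, since there is no maximum principle. Liu and Yin \cite{LY2} obtained finite time blow-up for maps from $\Ss^4$ into specially constructed targets, in which a global solution would have to develop a neck. This mechanism is not available for a sphere, where a bubble passes through every point. For equivariant maps from the ball into $\Ss^4$, Cooper \cite{Co} found solutions which blow up in finite or in infinite time. As far as we know, finite time blow-up has remained open for every round sphere and every domain.

To state our results, let $e$ be the last basis vector of $\Real^5$ and let
\[
\omega(y):=\Big(\frac{2y}{1+|y|^2},\frac{|y|^2-1}{1+|y|^2}\Big),\qquad y\in\Real^4 .
\]
This is a biharmonic map into $\Ss^4$ with $\omega(\infty)=e$ and energy $E_0:=64\pi^2$. Let $\cP$ be the compact manifold of pairs $(a,Q)$, where $a\in M$ and $Q:T_aM\oplus\Real\to\Real^5$ is a linear isometry. Fix $r_0$ less than half the injectivity radius, and a radial cutoff function $\chi$ which equals $1$ on $B_{r_0}$ and is supported in $B_{2r_0}$. For $p=(a,Q,\lambda)\in\cP\times(0,\infty)$ define, in normal coordinates $x$ at $a$,
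\[
W_p(x):=\chi(x)\,Q\big(\omega(x/\lambda)-e\big).
\]
Degrees are taken modulo $2$ if $M$ is not orientable.

\begin{thm}\label{blowthm}
Let $v_0\in C^\infty(M,\Ss^4)$ and $\eps>0$. There is $u_0\in C^\infty(M,\Ss^4)$ with
\[
\|u_0-v_0\|_{L^2}+|E(u_0)-E(v_0)-64\pi^2|<\eps
\]
such that the smooth solution $u$ of \eqref{flow} with $u(0)=u_0$ has maximal existence time $T_*<\eps$. The degree of $u_0$ can be prescribed to be either of $\deg v_0\pm1$. Moreover, there are parameters $p(t)=(a(t),Q(t),\lambda(t))$ with
\[
\sup_{t<T_*}\|u(t)-v_0-W_{p(t)}\|_{H^2}<\eps,\qquad \liminf_{t\to T_*}\lambda(t)=0 .
\]
\end{thm}

By Hopf's theorem, maps $M\to\Ss^4$ are classified by their degree. A solution with values in an equator of $\Ss^n$ is also a solution into $\Ss^n$, and all maps $M\to\Ss^n$ are homotopic if $n\ge5$. We therefore obtain the following.

\begin{cor}
For every closed Riemannian four-manifold $M$ and every $n\ge4$, each homotopy class of maps $M\to\Ss^n$ contains a smooth map whose biharmonic map heat flow blows up in finite time.
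\end{cor}

Our second result concerns uniqueness. Rupflin \cite{Ru1} proved that weak solutions of \eqref{flow} are unique if their energy does not increase. A condition of this kind is needed even for generic smooth data. For the harmonic map flow, compare the examples of \cite{BDH,To1}.

\begin{thm}\label{reversethm}
For every $v_0$ in an open and dense subset of $C^\infty(M,\Ss^4)$ there are $T>0$ and a smooth solution $u$ of \eqref{flow} on $M\times(0,T]$ with $\deg u(t)=\deg v_0+1$ and
\[
u(t)\to v_0\ \text{ in }L^2,\qquad E(u(t))\to E(v_0)+64\pi^2\qquad\text{as }t\to0 .
\]
In particular, weak solutions with initial value $v_0$, bounded energy and $\partial_tu\in L^2(M\times(0,T))$ are not unique.
\end{thm}

Both theorems come from the interaction between a bubble and the map to which it is attached. For a smooth map $v:M\to\Ss^4$ and an orthonormal basis $e_1,\dots,e_4$ of $T_aM$, let
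\[
\ell_v(a,Q):=-\sum_{i=1}^4\partial_iv(a)\cdot Qe_i,\qquad \cP_v:=\{(a,Q)\in\cP: Qe=v(a)\}.
\]
We will see that the interaction energy is $\frac12E_0\lambda\,\ell_v(a,Q)$ to leading order. We call $v$ \emph{unbalanced} if $0$ is a regular value of $\ell_v$ on $\cP_v$. Unbalanced maps are open and dense (Lemma \ref{generic}). Given such a map $v_0$ and $\sigma>0$, set
\begin{align*}
\cV&:=\{v\in C^\infty(M,\Ss^4):\|v-v_0\|_{H^{20}}<\sigma\},\\
\cU&:=\{u\in C^\infty(M,\Ss^4):\lambda+\|u-v_0-W_p\|_{H^2}<\sigma\text{ for some }p=(a,Q,\lambda)\}.
\end{align*}

\begin{thm}\label{keythm}
Let $v_0$ be unbalanced, let $\sigma$ be small and put $\alpha=1/36$. For each $u\in\cU$ there is $p=(a,Q,\lambda)$ such that for all $v\in\cV$
\[
\lambda+\|u-v-W_p\|_{H^2}^2\le C\,\Theta^{2-\alpha}\big(\|u-v\|_{H^{-8}}+\Theta^2\big)^{\alpha},
\]
where $\Theta=\|\tau(u)-\tau(v)\|_{L^2}+\|u-v\|_{L^2}$.
\end{thm}

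Thus the size of a bubble on an approximate biharmonic map is bounded by the error in the equation. The sphere enters the proof through the conservation law
\begin{equation}\label{conservation}
\Delta(\Delta u\wedge u)-2\dv(\Delta u\wedge\nabla u)=\tau(u)\wedge u,
\end{equation}
which goes back to \cite{CWY,Wa1} and is also the basis of \cite{BL}. In Section \ref{energy} we expand the energy near a bubble and use \eqref{conservation} to estimate the remainder. In Section \ref{balance} we combine these estimates with Pohozaev identities to prove Theorem \ref{keythm}. Expansions of this type originate in the work of Bahri and Coron \cite{BC}. The closest relatives of Theorem \ref{keythm} are the repulsion and {\L}ojasiewicz estimates for almost harmonic maps of Topping \cite{To2} and Rupflin \cite{Ru2}, and the balancing conditions of Yin \cite{Yin}.

A bubble should shrink where $\ell_v>0$ and grow where $\ell_v<0$. The difficulty is that a small bubble can rotate and travel very quickly, so that shrinking is expected to be unstable; see \cite{BW} for a second order analogue. We do not follow this motion. Instead we attach a bubble at every point of $M$ with every rotation, and suppose that all the resulting solutions are smooth up to a time $T$. An intersection argument then selects one solution whose bubble is in a position with positive interaction energy at time $T$. (The topological selection of unstable parameters is a familiar device; see \cite{CMM}.) The estimates of Section \ref{stability} show that this solution dissipates very little energy relative to \emph{every} nearby smooth solution. In Section \ref{blowup} we apply this to a sequence of better and better smooth comparison solutions, and find that the bubble has vanished before time $T$ after all. In Section \ref{reverse} the opposite sign of $\ell_v$ gives Theorem \ref{reversethm}. The appendix collects the background material.

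\begin{rem}
The argument does not determine the rate or the location of the blow-up, and it does not treat the targets $\Ss^2$ and $\Ss^3$.
\end{rem}

We write $\|\cdot\|$ for the norm of $H^2(M)$, $B_\rho$ for the geodesic ball around $a$, and $D_R$ for the ball in $\Real^4$. For vectors $b,b'$ we let $b\wedge b'=b\,b'^T-b'b^T$. The constants $c,C>0$ depend only on $M$ and on the unbalanced map $v_0$. The number $\sigma$ will be decreased finitely many times, and the constants do not depend on it.

\section{Energy Estimates}\label{energy}

The map $\omega$ satisfies $\Delta^2\omega=\mu\omega$, where $\mu=384(1+|y|^2)^{-4}$. Given $p=(a,Q,\lambda)$ with $\lambda$ small, write $W=W_p$, $r=\lambda+\dist(\cdot,a)$ and $\omega_\lambda(x)=\omega(x/\lambda)$. Let $\mu_\lambda(x)=\lambda^{-4}\mu(x/\lambda)$ on $B_{r_0}$ and $\mu_\lambda=0$ elsewhere. The metric is Euclidean up to $O(|x|^2)$ in normal coordinates, so
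\begin{equation}\label{Wpoint}
|\nabla^jW|\le C\lambda r^{-1-j}\quad(0\le j\le4),\qquad \Delta^2W=\mu_\lambda Q\omega_\lambda+O(\lambda r^{-3}).
\end{equation}
Since $r^2\mu_\lambda\le C\lambda r^{-3}$, we may take integrals against $\mu_\lambda$ with respect to $dx$. We will constantly use the embedding $H^2\subset W^{1,4}$ and the bounds
\begin{equation}\label{Wnorms}
\begin{gathered}
\|W\|_{L^2}+\int|\nabla^2W||\nabla W|\le C\lambda,\\
\|\lambda r^{-2}\|_{L^2}+\|\lambda r^{-3}\|_{L^{4/3}}\le C\lambda^{3/4}.
\end{gathered}
\end{equation}
For $u\in\cU$ and $v\in\cV$ put
\[
w=u-v,\quad \xi=w-W,\quad \zeta=\xi+v(a)-Qe,\quad h(y)=Q^{-1}u(\exp_a\lambda y)-\omega(y).
\]
Then
\begin{equation}\label{zdef}
z:=u-W-Qe=\zeta+v-v(a),
\end{equation}
and $h(y)=Q^{-1}z(\exp_a\lambda y)$ for $|y|\le r_0/\lambda$. We do not assume that $Qe$ is close to $v(a)$, so the bubble may be attached by a long neck.

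\begin{lem}\label{necklem}
Suppose that $\nu=\lambda+\|\xi\|$ is small. Then $\|h\|_{H^2(D_2)}\le C\nu$ and
\[
\rho^{-1}\|\zeta\|_{L^4(B_\rho)}\le C\nu\big(1+\log(\rho/\lambda)\big)\quad\text{for }\lambda\le\rho\le2r_0 .
\]
Moreover $|Qe-v(a)|\le C\nu|\log\lambda|$ and $\|w\|_{L^2}\ge c\lambda^2$.
\end{lem}

\begin{proof}
By scaling, $\|\nabla h\|_{L^4(D_2)}+\|\nabla^2h\|_{L^2(D_2)}\le C\nu$. Differentiating $|\omega+h|=1$ gives $|h\cdot\nabla\omega|\le|\nabla h|$. By Poincar\'e's inequality the mean $\bar h$ of $h$ on $D_2$ therefore satisfies $\|\bar h\cdot\nabla\omega\|_{L^4(D_2)}\le C\nu$. The left side is a norm in $\bar h\in\Real^5$. This proves the first claim, and the second for $\rho=\lambda$. The means of $\zeta$ on $B_\rho$ and $B_{2\rho}$ differ by at most $C\|\nabla\zeta\|_{L^4}\le C\nu$, which gives the second claim in general. The third follows from the case $\rho=r_0$. Finally, the rescaling of $w$ is within $C\nu$ of $Q\omega-v(a)$ in $L^2(D_1)$, and $\omega$ is not constant.
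\end{proof}

Let $\cK$ be the $15$-dimensional space spanned by the fields $\partial_i\omega$, $y\cdot\nabla\omega$ and $A\omega$ with $A\in so(5)$.

\begin{lem}\label{modlem}
There is a map $u\mapsto p(u)=(a,Q,\lambda)$ on $\cU$, continuous in the $H^2$ norm, such that
\begin{equation}\label{orth}
\int_{D_1}h\cdot Z=0\qquad\text{for all }Z\in\cK .
\end{equation}
If $p'=(a',Q',\lambda')$ is any parameter with $\nu':=\lambda'+\|u-v_0-W_{p'}\|<\sigma$, then
\[
\dist(a,a')/\lambda'+|\log(\lambda/\lambda')|+|Q-Q'|+\|W_p-W_{p'}\|\le C\nu',
\]
where $Q$ and $Q'$ are compared by parallel transport.
\end{lem}

\begin{proof}
Measure distances between parameters by the first three terms on the left. At $p'$ we have $\|h\|_{H^2(D_2)}\le C\nu'$ by Lemma \ref{necklem}. The derivatives of $h$ with respect to the $15$ parameters form a basis of $\cK$, up to an error $O(\nu')$ in $L^2(D_1)$. The inverse function theorem gives a unique solution of \eqref{orth} in a ball of fixed radius around $p'$. It satisfies the estimate and depends continuously on $u$.

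It remains to see that the solution does not depend on $p'$. If $p''$ is another choice, then $\|W_{p'}-W_{p''}\|<2\sigma$. This forces the distance between $p'$ and $p''$ to tend to zero with $\sigma$. Indeed, the two bubbles cannot separate in position or in scale, so otherwise we would find $(b,s,R)\ne(0,1,I)$ with $R\in O(5)$ and $R\omega((y-b)/s)-\omega(y)$ constant. Comparing images shows that the constant is zero. Then $y\mapsto(y-b)/s$ corresponds to an isometry of $\Ss^4$, so $b=0$, $s=1$ and $R=I$.
\end{proof}

From now on $p=p(u)$. To a pair $(u,v)\in\cU\times\cV$ we associate the numbers
\begin{gather*}
d=\|w\|_{L^2},\qquad \theta=\|\tau(u)-\tau(v)\|_{L^2},\qquad \Theta=\theta+d,\\
\cD=\lambda+\|\xi\|^2,\qquad \cE=\|\Delta w\|_{L^2}^2+d^2-E_0 .
\end{gather*}
Note that $\lambda+\|\xi\|\le C\sigma$ and $\|w\|_{H^1}^2\le C\cD$. By Lemma \ref{necklem}, for each fixed $\delta>0$ and $\sigma$ small enough,
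\begin{equation}\label{longneck}
|Qe-v(a)|\ge\delta\quad\Longrightarrow\quad\lambda\le\|\xi\|^3 .
\end{equation}

The next two propositions are proved by contradiction, using the following lemma. The space $\cH$ and the quadratic form $J$ are defined in Appendix \ref{bubbleapp}. We suppress the index of sequences.

\begin{lem}\label{complem}
Consider a sequence of pairs $(u,v)$ with $\sigma\to0$ and $\lambda^{3/4}=o(n)$, where $n=\|\xi\|$. Along a subsequence, $h/n$ converges weakly in $H^2_{loc}(\Real^4)$ to a field $\phi\in\cH$, and
\[
\int|\Delta\phi|^2\le\liminf n^{-2}\|\Delta\xi\|_{L^2}^2,\qquad n^{-2}\int\mu_\lambda|\zeta|^2\to\int\mu|\phi|^2 .
\]
If $J(\phi)\le0$, then $\phi=0$ and
\begin{equation}\label{small}
\big\||\nabla^2W||\zeta|\big\|_{L^2}+\big\||\nabla^2W||\nabla\zeta|\big\|_{L^{4/3}}+\big\||\nabla W||\nabla\zeta|\big\|_{L^2}=o(n).
\end{equation}
\end{lem}

\begin{proof}
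By Lemma \ref{necklem}, $h/n$ is bounded in $H^2(D_R)$ for each $R$. By \eqref{zdef} it differs from the rescaling of $Q^{-1}\zeta/n$ by $o(1)$ in $C^2(D_R)$. Scale invariance and lower semicontinuity give $\nabla\phi\in L^4$, $\nabla^2\phi\in L^2$ and the first inequality. The identity $2\omega\cdot h=-|h|^2$ gives $\omega\cdot\phi=0$. If $J(\phi)\le0$, then $\phi\in\cK$ by Lemma \ref{nondeg}, and \eqref{orth} shows that $\phi=0$.

The remaining quantities are scale invariant. After division by the appropriate power of $n$, their parts over $B_{R\lambda}$ converge by Rellich's theorem. Their parts outside $B_{R\lambda}$ are $O(R^{-1/2})$ by \eqref{Wpoint} and Lemma \ref{necklem}.
\end{proof}

\begin{prop}\label{expansion}
For all $(u,v)\in\cU\times\cV$,
\[
c\|\xi\|^2-C\lambda^{3/2}\le\cE-\tfrac12E_0\lambda\,\ell_v(a,Q)\le C\|\xi\|^2+C\lambda^{3/2}.
\]
In particular $c\|\xi\|^2-C\lambda\le\cE\le C\cD$.
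\end{prop}

\begin{proof}
By \eqref{Wpoint}, \eqref{Wnorms} and \eqref{moments},
\[
\|\Delta W\|_{L^2}^2=E_0+O(\lambda^{3/2}),\qquad \int\Delta W\cdot\Delta\xi=\int\mu_\lambda Q\omega_\lambda\cdot\xi+O(\lambda^{3/4}\|\xi\|).
\]
We have $\xi=z-(v-Qe)$. On $B_{r_0}$ both $Q\omega_\lambda$ and $Q\omega_\lambda+z$ are unit vectors, so $2Q\omega_\lambda\cdot z=-|z|^2$. Expanding $v$ at $a$ and using \eqref{moments} again, we find
\[
2\int\mu_\lambda Q\omega_\lambda\cdot\xi=-\int\mu_\lambda|z|^2+\tfrac12E_0\lambda\,\ell_v(a,Q)+O(\lambda^2).
\]
Lemma \ref{necklem} gives $\int\mu_\lambda|\zeta|^2\le C(\lambda+\|\xi\|)^2$, and $\int\mu_\lambda|v-v(a)|^2\le C\lambda^2$. Altogether
\[
\cE-\tfrac12E_0\lambda\,\ell_v=\|\Delta\xi\|_{L^2}^2+\|\xi\|_{L^2}^2-\int\mu_\lambda|\zeta|^2+O\big(\lambda^{3/4}\|\xi\|+\lambda^{3/2}\big).
\]
This proves the upper bound. If the lower bound failed for every choice of $\sigma,c,C$, there would be a sequence as in Lemma \ref{complem} with
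\[
\|\Delta\xi\|_{L^2}^2+\|\xi\|_{L^2}^2\le\int\mu_\lambda|\zeta|^2+o(n^2).
\]
Then $J(\phi)\le0$, so $\phi=0$ and the right side is $o(n^2)$. But the left side is at least $cn^2$.
\end{proof}

\begin{prop}\label{elliptic}
Let $F=\tau(u)\wedge u-\tau(v)\wedge v$. Then
\[
\|\xi\|\le C\big(\|F\|_{H^{-2}}+d+\lambda^{3/4}\big).
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence as in Lemma \ref{complem} with $\|F\|_{H^{-2}}+d=o(n)$. Since $\|\xi\|_{L^2}\le d+C\lambda$, interpolation gives $\|\xi\|_{H^1}=o(n)$.

We first show that $\phi=0$. Let $\Omega\in C^\infty_c(\Real^4,so(5))$. The functions $Q\Omega(x/\lambda)Q^{-1}$ are bounded in $H^2$. Testing $F$ with them and rescaling gives
\[
\int_{\Real^4}\Delta(\omega+h)\cdot\Delta\big(\Omega(\omega+h)\big)=o(n),
\]
because the contributions of $v$ and of the curvature are $O(\lambda^2)$. The term without $h$ vanishes, and the term quadratic in $h$ is $O(n^2)$. In the limit,
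\[
\int\Delta\phi\cdot\Delta\psi-\mu\,\phi\cdot\psi=0\qquad\text{for }\psi=\Omega\omega .
\]
Every $\psi\in C_c^\infty\cap\cH$ has this form, with $\Omega=\psi\wedge\omega$, and these fields are dense in $\cH$. Hence $J(\phi)=0$, and \eqref{small} holds. By \eqref{Wnorms}, it remains true with $z$ in place of $\zeta$.

Next we estimate the part of $\Delta\xi$ which is tangent to the sphere at $u$. Let
\[
\cB(f,g)=\Delta^2f\wedge g-\Delta f\wedge\Delta g=\Delta(\Delta f\wedge g)-2\dv(\Delta f\wedge\nabla g),
\]
so that \eqref{conservation} reads $\cB(u,u)=\tau(u)\wedge u$. Then
\[
F=\cB(v,w)+\cB(W,W+Qe)+\cB(W,z)+\cB(\xi,u).
\]
In $H^{-2}$ the first term is $O(d)$. The second equals $\Delta^2W\wedge(W+Qe)=O(\lambda r^{-3})$, so it is $O(\lambda^{3/4})$. The third is $o(n)$ by \eqref{small} and the divergence form of $\cB$. Hence $\cB(\xi,u)=o(n)$ in $H^{-2}$.

Now write $u=\xi+(v+W)$, and integrate by parts once in the term containing $v+W$. For $\Omega\in H^2(M,so(5))$ we get
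\begin{multline*}
\Big|\int(\Delta\xi\wedge\nabla u)\cdot\nabla\Omega\Big|\le Cn^2\|\Omega\|\\
+C\int|\nabla\xi|\big(|\nabla^2(v+W)||\nabla\Omega|+|\nabla(v+W)||\nabla^2\Omega|\big)=o(n)\|\Omega\|,
\end{multline*}
by \eqref{small} and $\|\xi\|_{H^1}=o(n)$. Thus $\Delta(\Delta\xi\wedge u)=o(n)$ in $H^{-2}$. Since also $\int\Delta\xi\wedge u=-\int\nabla\xi\wedge\nabla u=o(n)$, we conclude that $\|\Delta\xi\wedge u\|_{L^2}=o(n)$.

For the normal part we use $u\cdot\Delta u=-|\nabla u|^2$, the same identity for $v$, and $(W+Qe)\cdot\Delta W=-|\nabla W|^2+O(\lambda)$. They give
\[
u\cdot\Delta\xi=|\nabla v|^2+|\nabla W|^2-|\nabla u|^2-w\cdot\Delta v-z\cdot\Delta W+O(\lambda).
\]
After expanding $|\nabla u|^2$, every remaining term is $o(n)$ in $L^2$, by \eqref{Wnorms}, \eqref{small} and $\|\xi\|_{H^1}+d=o(n)$. Therefore $n\le C(\|\Delta\xi\|_{L^2}+\|\xi\|_{L^2})=o(n)$, a contradiction.
\end{proof}

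\section{Balancing -- Proof of Theorem \ref{keythm}}\label{balance}

Let $\kappa=v\cdot\Delta^2v$. If $\psi:M\to\Real^5$ is smooth and $\psi\cdot u=0$, then $\psi\cdot v=-\psi\cdot w$, and hence
\begin{equation}\label{test}
\int\Delta w\cdot\Delta\psi=\int\big(\tau(u)-\tau(v)+\kappa w\big)\cdot\psi .
\end{equation}
We use this with $\psi$ generated by motions of the domain and of the target. For a vector field $X$ and a function $\Omega:M\to so(5)$ let
\[
\cN_{X,\Omega}(w):=\int\Delta w\cdot\Delta(X\cdot\nabla w+\Omega w).
\]
Let $S$ be the trace-free symmetric part of $\nabla X$, and $Y=\Delta X+\operatorname{Ric}X$. Commuting derivatives and integrating $X\cdot\nabla|\Delta w|^2$ by parts gives
\begin{equation}\label{Nform}
\cN_{X,\Omega}(w)=\int\Delta w\cdot\big(2S^{ij}\nabla_i\nabla_jw+Y\cdot\nabla w+2\nabla^i\Omega\,\nabla_iw+(\Delta\Omega)w\big).
\end{equation}
In particular, by \eqref{Wnorms},
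\begin{equation}\label{Nbound}
|\cN_{0,\Omega}(w)|\le C\|\Omega\|_{C^2}\,\cD .
\end{equation}

\begin{prop}\label{pohozaev}
For all $(u,v)\in\cU\times\cV$ we have $\lambda\le C\big(\Theta^4+\Theta\|\xi\|+\|\xi\|^2\big)$.
\end{prop}

\begin{proof}
By \eqref{longneck} we may assume that $|Qe-v(a)|<\delta$, for a small constant $\delta$ chosen below. Choose $(a,Q')\in\cP_v$ with $|Q-Q'|\le C\delta$. For $b\in T_aM$, $s\in\Real$ and $A\in so(5)$ let
\[
X=\chi(x)(b+sx),\qquad \Omega=-(X\cdot\nabla v)\wedge v+P_vAP_v,
\]
where $P_v=I-vv^T$. The operator $L=X\cdot\nabla+\Omega$ satisfies $Lv=0$. Differentiating this identity at $a$ gives
\[
\partial_i\Omega(a)\,v(a)=-\Omega(a)\partial_iv-\nabla^2v(e_i,b)-s\,\partial_iv .
\]
Let $V$ be the tangent vector of $\cP$ at $(a,Q')$ with horizontal part $b$ and vertical part $-\Omega(a)Q'$. It is tangent to $\cP_v$, and every tangent vector of $\cP_v$ arises from some $b$ and $A$. The last formula says that
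\begin{equation}\label{derivative}
\sum_iQ'e_i\cdot\partial_i\Omega(a)\,Q'e=s\,\ell_v(a,Q')+\partial_V\ell_v .
\end{equation}
Since $v_0$ is unbalanced and $v$ is close to $v_0$ in $C^2$, we can choose $b,s,A$ of norm at most $1$ so that \eqref{derivative} is at least $2c$. If $\delta$ is small, the left side is still at least $c$ when $Q'$ is replaced by $Q$.

We now evaluate \eqref{Nform} on $W$. We have $S(a)=0$, so $S=S_1(x)+O(|x|^2)$ with $S_1$ linear. Replace $S$ by $S_1$, replace $Y$ and $\nabla\Omega$ by their values at $a$, and pass to the Euclidean metric and the uncut bubble. The errors, and the term containing $\Delta\Omega$, are $O(\lambda^2|\log\lambda|)$. The integrals of $\Delta\omega\cdot S_1^{ij}(y)\partial_i\partial_j\omega$ and $\Delta\omega\cdot\partial_i\omega$ converge, and they vanish because the integrands are odd. By \eqref{torque},
\[
\cN_{X,\Omega}(W)=-\tfrac14E_0\lambda\sum_iQe_i\cdot\partial_i\Omega(a)\,Qe+O(\lambda^{3/2})\le-c\lambda .
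\]
Since $|S|\le Cr$, the bounds \eqref{Wnorms} also give
\[
|\cN_{X,\Omega}(w)-\cN_{X,\Omega}(W)|\le C\big(\lambda^{3/4}\|\xi\|+\|\xi\|^2\big).
\]
Finally, $Lw=Lu$ is orthogonal to $u$, so \eqref{test} applies and
\[
|\cN_{X,\Omega}(w)|\le C\Theta\|w\|_{H^1}\le C\Theta\big(\lambda^{3/4}+\|\xi\|\big).
\]
The proposition follows from these three estimates and Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keythm}]
We may assume that $\Theta\le1$. Since $\|F\|_{L^2}\le C\Theta$, Proposition \ref{elliptic} gives $\|\xi\|\le C(\Theta+\lambda^{3/4})$. Inserting this into Proposition \ref{pohozaev}, we obtain
\begin{equation}\label{crude}
\cD\le C\Theta^2 ,
\end{equation}
which is also true for $\Theta>1$. For smooth $\Omega:M\to so(5)$,
\[
\int\Delta^2u\cdot\Omega u-\Delta^2v\cdot\Omega v=\int w\cdot\big(\Delta^2(\Omega v)-\Omega\Delta^2v\big)+\cN_{0,\Omega}(w).
\]
Since $H^8\subset C^4$, this and \eqref{Nbound} show that $\|F\|_{H^{-8}}\le C(d+\Theta^2)$.

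Let $m=\|w\|_{H^{-8}}+\Theta^2$. By \eqref{crude} we have $\|w\|_{H^1}\le C\Theta$. Interpolating twice, we find
\[
d+\Theta^2\le C\Theta^{8/9}m^{1/9},\qquad \|F\|_{H^{-2}}\le C\Theta^{3/4}(d+\Theta^2)^{1/4}\le C\Theta^{1-\alpha}m^\alpha .
\]
The terms $d\le\Theta^{3/4}d^{1/4}$ and $\lambda^{3/4}\le C\Theta^{3/2}$ obey the same bound. Thus $\|\xi\|\le C\Theta^{1-\alpha}m^\alpha$ by Proposition \ref{elliptic}. Proposition \ref{pohozaev} and \eqref{crude} now give $\cD\le C(\Theta^4+\Theta\|\xi\|)\le C\Theta^{2-\alpha}m^\alpha$.
\end{proof}

We record one consequence. The theorem gives $\cD\le C\Theta^{2-\alpha}d^\alpha+C\Theta^{2+\alpha}$, and we also know that $\cD\le C\sigma$. Hence $\cD\le C\Theta^{2-\alpha}d^\alpha+C\sigma^{\alpha/3}\Theta^2$. By Young's inequality, for each fixed $\eta>0$ and $\sigma$ small enough,
\begin{equation}\label{absorb}
\cD\le\eta\,\theta^2+C_\eta d^2 .
\end{equation}

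\section{Stability Bounds}\label{stability}

We now compare a solution carrying a bubble with a solution that has none. If $u$ and $v$ both solve \eqref{flow}, then $\theta=\|\partial_tw\|_{L^2}$.

\begin{prop}\label{stabprop}
Let $u$ and $v$ solve \eqref{flow} on $[t_0,t_1]$, with values in $\cU$ and $\cV$ respectively. Let $I=\int_{t_0}^{t_1}\theta^2\,dt$. If $t_1-t_0\le c$, then
\begin{align}
d(t_1)^2&\le2d(t_0)^2+2(t_1-t_0)I,\label{dbound}\\
\cE(t_1)+\tfrac12I&\le\cE(t_0)+Cd(t_0)^2,\label{relenergy}\\
\|w(t_1)\|_{H^{-8}}&\le C\big(d(t_0)+I\big).\label{weak}
\end{align}
\end{prop}

\begin{proof}
The first estimate is the Cauchy--Schwarz inequality. For the second, let $\Omega=\partial_tv\wedge v$, so that $\partial_tv=\Omega v$. The field $\psi=\partial_tw-\Omega w=\partial_tu-\Omega u$ is orthogonal to $u$. By \eqref{test} and \eqref{Nbound},
\begin{align*}
\frac{d}{dt}\|\Delta w\|_{L^2}^2&=2\int(-\partial_tw+\kappa w)\cdot(\partial_tw-\Omega w)+2\cN_{0,\Omega}(w)\\
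&\le-2\theta^2+C(\theta d+d^2+\cD).
\end{align*}
By \eqref{absorb} this is at most $-\theta^2+Cd^2$. Integrating and using \eqref{dbound} gives \eqref{relenergy}.

For \eqref{weak}, let $\phi_1\in C^\infty(M,\Real^5)$ with $\|\phi_1\|_{H^8}\le1$. Since $v\cdot w=-\frac12|w|^2$, the part of $\phi_1$ normal to the sphere at $v(t_1)$ contributes $O(d(t_1)^2)$ to $\int w\cdot\phi_1$. For the tangential part, solve
\[
P_v\big(\partial_t\phi-\Delta^2\phi+\kappa\phi\big)=0,\qquad \phi\cdot v=0,\qquad \phi(t_1)=P_{v(t_1)}\phi_1
\]
backwards in time. This is a linear parabolic system on the bundle $v^*T\Ss^4$, and $v$ is bounded in $H^{20}$. So $\phi$ is bounded in $H^8$, and hence in $C^4$. Then $\partial_t\phi$ is bounded too, its normal part being $-(\phi\cdot\partial_tv)v$. Apply \eqref{test} to $\psi=\Omega u=\phi+\Omega w$, where now $\Omega=\phi\wedge v$. As $w\cdot\Omega w=0$, the result is
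\[
\frac d{dt}\int w\cdot\phi=\int w\cdot\big(\partial_t\phi-\Delta^2\phi+\kappa\phi\big)-\int\partial_tw\cdot\Omega w-\cN_{0,\Omega}(w).
\]
The bracket is a bounded multiple of $v$, so the first integral is $O(d^2)$. By \eqref{Nbound} and \eqref{crude}, the whole right side is $O(\Theta^2)$. Integrating and using \eqref{dbound} gives \eqref{weak}.
\end{proof}

We next define the initial data. Let $\lambda_0$ be small. For $q\in\cP_{v_0}$ and $W=W_{(q,\lambda_0)}$, let $u_q$ be the maximal smooth solution of \eqref{flow} with
\[
u_q(0)=\frac{v_0+W}{|v_0+W|}.
\]
On $B_{r_0}$ we have $|v_0+W|^2-1=2(v_0-v_0(a))\cdot W$. It follows that
\[
|\nabla^j(u_q(0)-v_0-W)|\le C\lambda_0r^{-j}\quad\text{on $M$, for }j\le2 .
\]
By Lemma \ref{modlem}, the parameters $(a,Q)$ of $u_q(0)$ are within $C\lambda_0^{3/4}$ of $q$, and the pair $(u_q(0),v_0)$ satisfies
\begin{equation}\label{initial}
|\lambda/\lambda_0-1|+\|\xi\|\le C\lambda_0^{3/4},\qquad d\le C\lambda_0 .
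\end{equation}
The map $u_q(0)$ is uniformly close to $v_0$ outside a small ball, and to $Q\omega_{\lambda_0}$ inside it. So its degree is $\deg v_0\pm1$. If $M$ is orientable, then $\cP_{v_0}$ has two components and they realize the two signs. Otherwise it is connected. We also note that
\begin{equation}\label{totalenergy}
E(u)-E(v)=\|\Delta w\|_{L^2}^2+2\int\Delta^2v\cdot w=E_0+O(\cD^{1/2}).
\end{equation}

\begin{lem}\label{trap}
Let $\bar v$ be the smooth solution with $\bar v(0)=v_0$. Suppose that $T$ is small in terms of $\sigma$, and that $\lambda_0$ is small. Then $\|\bar v(t)-v_0\|_{H^{20}}\le\sigma/2$ on $[0,T]$. For every $q\in\cP_{v_0}$ and every $t\le T$ at which $u_q$ is defined, we have $u_q(t)\in\cU$ and
\[
\cD\big(u_q(t),\bar v(t)\big)\le C\big(\lambda_0^{1/4}+t^{1/3}\big).
\]
\end{lem}

\begin{proof}
The first claim is continuity. As long as $u_q$ stays in $\cU$, Proposition \ref{expansion}, \eqref{relenergy} and \eqref{initial} give
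\[
\|\xi(t)\|^2+\int_0^t\theta^2\le C\big(\lambda_0+\lambda(t)\big).
\]
By Lemma \ref{necklem} and \eqref{dbound}, $\lambda(t)^4\le Cd(t)^2\le C(\lambda_0+t\lambda(t))$. This proves the bound on $\cD$. For $T$ and $\lambda_0$ small it implies $\lambda+\|u_q-v_0-W_p\|\le\frac34\sigma$, so $u_q$ cannot leave $\cU$.
\end{proof}

\section{Finite Time Blow-up -- Proof of Theorem \ref{blowthm}}\label{blowup}

By Lemma \ref{generic} we may assume that $v_0$ is unbalanced. Let $\cP'$ be the component of $\cP_{v_0}$ which gives the desired degree. It is a closed submanifold of $\cP$ of codimension four. By Lemma \ref{generic} there is $(a_0,Q_0)\in\cP'$ with $\ell_{v_0}(a_0,Q_0)>0$. Let $y_0=v_0(a_0)=Q_0e$. For a unit vector $n\in\Real^5$ let $R_n$ be the reflection in $n^\perp$, and define
\[
\Gamma:=\{(a_0,R_nR_{y_0}Q_0):n\in\Ss^4\}\subset\cP .
\]
This is an embedded copy of $\Real P^4$. Since
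\[
R_nR_{y_0}Q_0e=2(n\cdot y_0)n-y_0,
\]
it meets $\cP_{v_0}$ only at $(a_0,Q_0)$, and the intersection is transverse. So the mod $2$ intersection number of $\cP'$ and $\Gamma$ is one. Consequently, \emph{the image of every continuous map $\cP'\to\cP$ which is homotopic to the inclusion meets $\Gamma$.}

\begin{lem}\label{sign}
If the parameters of $u\in\cU$ satisfy $(a,Q)\in\Gamma$, then $\cE(u,v)\ge0$ for every $v\in\cV$.
\end{lem}

\begin{proof}
There is $\delta>0$ such that $\ell_{v_0}\ge2c$ at all points of $\Gamma$ with $|Qe-y_0|\le2\delta$. At such points $\ell_v\ge c$ for all $v\in\cV$, and the claim follows from Proposition \ref{expansion}. At the other points of $\Gamma$ we have $|Qe-v(a)|\ge\delta$. Then $\lambda\le\|\xi\|^3$ by \eqref{longneck}, and $\cE\ge c\|\xi\|^2-C\lambda\ge0$.
\end{proof}

We now fix $\sigma$, small in terms of $\eps$ and of all the requirements above, and so small that Lemma \ref{continuation} applies. Then we fix $T<\eps$ as in Lemma \ref{trap} and Proposition \ref{stabprop}, and so small that property (F1) of Appendix \ref{flowapp} holds on $[0,T]$. The main step is the following improvement of the comparison solution. Let $\beta=1/80$ and $\gamma=\alpha\beta/3$.

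\begin{prop}\label{improve}
Let $u$ solve \eqref{flow} on $[0,T]$ with values in $\cU$, and suppose that $(a,Q)\in\Gamma$ at time $T$. Let $v$ solve \eqref{flow} on $[t_0,T]$ with $\|v(t)-v_0\|_{H^{20}}\le\frac34\sigma$. Suppose that
\[
\cD\big(u(t_0),v(t_0)\big)\le\delta,\qquad t_0+\delta^\gamma\le T,
\]
where $\delta$ is small in terms of $M$, $v_0$ and $\sigma$. Then there are a solution $v'$ on $[t_0,T]$ and a time $t_1\in[t_0,t_0+\delta^\gamma]$ such that
\[
\sup_{[t_0,T]}\|v'-v\|_{H^{20}}\le C\delta^{1/4},\qquad \cD\big(u(t_1),v'(t_1)\big)\le\delta^{1+\gamma}.
\]
\end{prop}

\begin{proof}
Let $\Pi$ be the projection onto the eigenfunctions of $-\Delta$ with eigenvalue at most $\delta^{-2\beta}$. At time $t_0$ we have $\|w\|_{H^1}\le C\delta^{1/2}$, and therefore
\begin{gather*}
\|\Pi w\|_{H^{20}}\le C\delta^{1/2-20\beta}=C\delta^{1/4},\qquad \|w-\Pi w\|_{L^2}\le C\delta^{1/2+\beta},\\
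\|\Pi w\|\le C\|\xi\|+C\delta^{-2\beta}\|W\|_{L^2}\le C\delta^{1/2}.
\end{gather*}
Let $v'$ be the solution with
\[
v'(t_0)=\frac{v+\Pi w}{|v+\Pi w|}(t_0).
\]
By (F1) it exists on $[t_0,T]$ and satisfies the first estimate, so it takes values in $\cV$. We mark the quantities belonging to the pair $(u,v')$ with a prime. The parameters $p$ depend only on $u$. Also $|u-v'|\le2|w-\Pi w|$ pointwise at time $t_0$, and $\|v'(t_0)-v(t_0)\|\le C\|\Pi w\|$. Hence
\[
\cD'(t_0)\le C\delta,\qquad d'(t_0)\le C\delta^{1/2+\beta}.
\]

By Lemma \ref{sign} we have $\cE'(T)\ge0$, while $\cE'(t_0)\le C\delta$ by Proposition \ref{expansion}. So \eqref{relenergy} gives $\int_{t_0}^T\theta'^2\le C\delta$. Then \eqref{dbound} and \eqref{weak} give
\[
\int_{t_0}^T\Theta'^2\,dt\le C\delta,\qquad \sup_{[t_0,T]}\|w'\|_{H^{-8}}\le C\delta^{1/2+\beta}.
\]
Choose $t_1\in[t_0,t_0+\delta^\gamma]$ with $\Theta'(t_1)^2\le C\delta^{1-\gamma}\le C\delta^{1/2+\beta}$. By Theorem \ref{keythm},
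\[
\cD'(t_1)\le C\delta^{(1-\gamma)(1-\alpha/2)}\,\delta^{\alpha(1/2+\beta)}\le C\delta^{1-\gamma+\alpha\beta}=C\delta^{1+2\gamma}.
\]
This is at most $\delta^{1+\gamma}$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowthm}]
Let $\lambda_0$ be small, and suppose that $u_q$ is smooth on $M\times[0,T]$ for every $q\in\cP'$. By Lemma \ref{trap} all these solutions stay in $\cU$. By (F1) and Lemma \ref{modlem}, the parameters $(a,Q)$ of $u_q(t)$ define a continuous map $\cP'\times[0,T]\to\cP$. At $t=0$ this map is uniformly close to the inclusion, hence homotopic to it. So there is $q\in\cP'$ such that $u=u_q$ has $(a,Q)\in\Gamma$ at time $T$.

By \eqref{initial} we have $\cD(u(0),v_0)\le\delta_0:=C\lambda_0$. Let $\delta_{j+1}=\delta_j^{1+\gamma}$. For $\lambda_0$ small,
\[
\sum_j\delta_j^\gamma\le T,\qquad C\sum_j\delta_j^{1/4}\le\sigma/4 .
\]
We may therefore apply Proposition \ref{improve} infinitely often, starting from the time $0$ and the solution $\bar v$. We obtain times $t_j\in[0,T]$ and solutions $v^j$ with
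\[
\lambda(t_j)\le\cD\big(u(t_j),v^j(t_j)\big)\le\delta_j\to0 .
\]
But $\lambda$ is continuous and positive on $[0,T]$. This is a contradiction.

Hence some $u_q$ with $q\in\cP'$ has maximal existence time $T_*\le T<\eps$. Its initial value has the required properties by \eqref{initial} and \eqref{totalenergy}. It stays in $\cU$ by Lemma \ref{trap}, so $\|u_q(t)-v_0-W_{p(t)}\|\le C\sigma$. Finally $\liminf_{t\to T_*}\lambda(t)=0$, since otherwise it would extend beyond $T_*$ by Lemma \ref{continuation}.
\end{proof}

\section{Reverse Bubbling -- Proof of Theorem \ref{reversethm}}\label{reverse}

\begin{proof}
Let $v_0$ be unbalanced, and let $\sigma$ and $T$ be as above. By Lemma \ref{generic}, the component of $\cP_{v_0}$ which raises the degree contains a point $q$ with $\ell_{v_0}(q)\le-c$. Consider the pair $(u_q,\bar v)$ and the function
\[
G(t)=\lambda_0+\int_0^t\theta^2 .
\]
By Proposition \ref{expansion} and \eqref{initial}, $\cE(0)+Cd(0)^2\le-c\lambda_0$ for $\lambda_0$ small. So \eqref{relenergy} and Proposition \ref{expansion} give
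\begin{equation}\label{Glambda}
cG(t)\le-\cE(t)\le C\lambda(t).
\end{equation}
In particular $\lambda(t)\ge c\lambda_0$, and $u_q$ is smooth on $[0,T]$ by Lemma \ref{continuation}.

We need a lower bound for $\lambda(t)$ which does not depend on $\lambda_0$. By \eqref{dbound}, \eqref{weak}, \eqref{Glambda} and \eqref{crude},
\[
d^2+\|w\|_{H^{-8}}\le CG\le C\cD\le C\Theta^2 .
\]
Theorem \ref{keythm} then gives $G\le C\Theta^{2+\alpha}$, so that $G^{1/(2+\alpha)}\le C\theta+CG^{1/2}$. Since $G\le C\sigma$, the last term can be absorbed if $\sigma$ was chosen small. Hence
\[
G'=\theta^2\ge c\,G^{2/(2+\alpha)},\qquad\text{and so}\qquad \lambda(t)\ge cG(t)\ge c\,t^{73}.
\]

Now let $\lambda_0\to0$. By Lemma \ref{continuation}, a subsequence of the solutions $u_q$ converges smoothly on compact subsets of $M\times(0,T]$ to a solution $u$, which has degree $\deg v_0+1$. By Lemma \ref{trap} and \eqref{totalenergy},
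\[
\|u(t)-\bar v(t)\|_{L^2}+\big|E(u(t))-E(\bar v(t))-E_0\big|\le Ct^{1/6}.
\]
This gives the behaviour as $t\to0$. The energy is bounded, so the identity $\frac d{dt}E(u)=-2\|\partial_tu\|_{L^2}^2$ shows that $\partial_tu\in L^2(M\times(0,T))$. Thus $u$ and $\bar v$ are two different weak solutions with the same initial value.
\end{proof}

\appendix
\section{Necessary Background}

\subsection{The flow}\label{flowapp}
Because $u\cdot\Delta^2u=-\Delta|\nabla u|^2-2\nabla u\cdot\nabla\Delta u-|\Delta u|^2$, equation \eqref{flow} is a semilinear parabolic system with a nonlinearity of order three. We use two known facts; see \cite{Ga,La,Wa2}.

\smallskip
(F1) Smooth initial data have a unique maximal smooth solution. On compact subintervals of its existence interval, it depends continuously on the data in $H^{20}$. For data in a bounded subset of $H^{20}$ there is a common existence time, up to which the solutions are bounded in $H^{20}$ and depend Lipschitz continuously on the data in that norm.

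\smallskip
(F2) For each $\Lambda$ there is $\eps_1>0$ with the following property. Let $u$ be a smooth solution on a bounded interval $[t_0,t_1)$ with $E(u(t_0))\le\Lambda$. Suppose that $\int_{B_\rho(x)}|\nabla^2u(t)|^2+|\nabla u(t)|^4<\eps_1$ for some $\rho>0$ and all $x$ and $t$. Then for each $s>0$ all derivatives of $u$ are bounded on $[t_0+s,t_1)$, in terms of $M$, $\Lambda$, $\rho$, $s$ and $t_1-t_0$.

\begin{lem}\label{continuation}
Let $\sigma$ be small. If a solution on $[t_0,t_1)$ stays in $\cU$ and satisfies $\lambda(t)\ge\lambda_1>0$, then the conclusion of {\rm(F2)} holds with $\rho$ depending only on $M$, $v_0$ and $\lambda_1$. In particular the solution extends smoothly beyond $t_1$.
\end{lem}

\begin{proof}
The map $u(t)$ differs by at most $C\sigma$ in $H^2$ from $v_0+W_{p(t)}$, whose $C^2$ norm is bounded in terms of $\lambda_1$.
\end{proof}

\subsection{The standard bubble}\label{bubbleapp}
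We identify $\Real^4\cup\{\infty\}$ with $\Ss^4$ by $\omega$. Then $\mu\,dy$ is $24$ times the volume form, and
\[
\int_{\Real^4}|\Delta\phi|^2=\int_{\Ss^4}\phi\cdot\mathsf P\phi ,
\]
where $\mathsf P=\Delta^2-2\Delta$ is the Paneitz operator. On spherical harmonics of degree $k$ it has the eigenvalue $k(k+1)(k+2)(k+3)$. This gives $\Delta^2\omega=\mu\omega$ and $E_0=\int\mu=24|\Ss^4|=64\pi^2$. By symmetry, and since $y\cdot(\omega_1,\dots,\omega_4)=1+\omega_5$,
\begin{equation}\label{moments}
\int\mu\,\omega=0,\qquad \int\mu\,y_i\,\omega=\tfrac14E_0\,e_i .
\end{equation}
For $A\in so(5)$, multiply the equation for $\omega$ by $y_iA(\omega-e)$ and integrate by parts twice. The boundary terms on $\partial D_R$ are $O(R^{-1})$, and \eqref{moments} gives
\begin{equation}\label{torque}
\int\Delta\omega\cdot A\,\partial_i\omega=-\tfrac18E_0\,e_i\cdot Ae .
\end{equation}

Let $\cH$ be the space of $\phi\in H^2_{loc}(\Real^4,\Real^5)$ with $\nabla\phi\in L^4$, $\nabla^2\phi\in L^2$ and $\phi\cdot\omega=0$. These are the $H^2$ tangent vector fields of $\Ss^4$. The smooth fields with compact support in $\Real^4$ are dense in $\cH$, because a point has zero $H^2$ capacity in dimension four. The subspace $\cK$ consists of the conformal Killing fields. Let
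\[
J(\phi):=\int_{\Real^4}|\Delta\phi|^2-\mu|\phi|^2=\int_{\Ss^4}\phi\cdot(\mathsf P-24)\phi .
\]
The following lemma is the infinitesimal form of the minimizing property of $\omega$; compare \cite{XY}.

\begin{lem}\label{nondeg}
For $\phi\in\cH$ we have $J(\phi)\ge0$, with equality only if $\phi\in\cK$.
\end{lem}

\begin{proof}
For $b\in\Real^5$, the field $Z=b-(b\cdot\omega)\omega\in\cK$ has mean $\frac45b$ on $\Ss^4$. Moreover $(\mathsf P-24)Z=-96(b\cdot\omega)\omega$ is normal to the sphere. So we can subtract such a field from $\phi$ without changing $J(\phi)$, and assume that $\phi$ has mean zero. Then $J(\phi)\ge0$, with equality only if $\phi=A\omega$ for a matrix $A$. Since $\phi\cdot\omega=0$, this matrix is antisymmetric.
\end{proof}

\subsection{Unbalanced maps}

\begin{lem}\label{generic}
The unbalanced maps are open and dense in $C^\infty(M,\Ss^4)$. If $v$ is unbalanced, then $\ell_v$ takes both signs on each component of $\cP_v$.
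\end{lem}

\begin{proof}
Openness follows from the compactness of $\cP$. Given $v$, choose maps $\psi_1,\dots,\psi_N\in C^\infty(M,\Real^5)$ whose $1$-jets span the space of $1$-jets at every point. For small $s\in\Real^N$ let $v_s$ be the radial projection of $v+\sum s_j\psi_j$ to $\Ss^4$. The map
\[
(s,a,Q)\mapsto\big(Qe,\,v_s(a),\,\ell_{v_s}(a,Q)\big)\in\Ss^4\times\Ss^4\times\Real
\]
is transverse to the product of the diagonal with $\{0\}$. Indeed, we can move $Qe$ by varying $Q$, and we can change $\ell_{v_s}$ alone by varying the differential of $v_s$ at $a$ while keeping its value fixed. By the transversality theorem, the map with $s$ fixed is transverse for almost every $s$. This says precisely that $v_s$ is unbalanced.

If $v$ is unbalanced, then $\ell_v$ does not vanish identically on any component of $\cP_v$. Composing $Q$ with $-I\in SO(T_aM)$ preserves the component and reverses the sign of $\ell_v$.
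\end{proof}

\end{document}
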